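\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill\ensuremath{\Box}\medskip}

\newcommand{\enter}{\mbox{\it enter}}
\newcommand{\pred}{\mbox{\it pred}}
\newcommand{\suc}{\mbox{\it succ}}
\newcommand{\lo}{\mbox{\it lo}}
\newcommand{\hi}{\mbox{\it hi}}
\newcommand{\Cat}{\mathrm{Cat}}

\title{Balancing Comparison Trees and Greedy Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every comparison-based algorithm on $n$ keys with $N$
possible executions can be simulated with $(1+\epsilon)\log N +
O(n(\log\log n)^2/\epsilon)$ comparisons, however many comparisons it
makes as written.  This holds even if the algorithm can perform an
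arbitrary greedy optimization in one step, such as finding the minimum
of a set, a minimum spanning tree, or a minimum-weight basis of a
matroid.  The simulation is randomized and never errs.  For algorithms
whose steps are comparisons, minima, and maxima we also give a
deterministic simulation with $O(\log N + n\sqrt{\log n})$ comparisons.
Thus counting leaves determines the depth needed for any comparison
problem, to within a constant factor and an additive $o(n\log n)$.
Fredman proved a theorem of this kind for sorting in 1976.  Our proofs
combine an encoding due to Miltersen, a weighted vote among the possible
executions, and an on-line rule for sorting nested clusters of keys.
All bounds count comparisons only.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\begin{table}[t]
\caption{Comparison bounds.  $n$ is the number of keys, $N$ is the
number of leaves of the given tree or program, and $\epsilon>0$ is a
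constant.  Starred rows allow zero-error randomization.  The previous
bounds are the best we know of; $O(n\log n)$ is the cost of sorting.}
\label{tab:bounds}
\begin{center}
\small
\begin{tabular}{l|l|l}
\hline
\multicolumn{1}{c|}{Problem} & \multicolumn{1}{c|}{Previous Bound} &
\multicolumn{1}{c}{New Bound} \\ \hline
Any comparison tree or min-max program & $O(n\log n)$ &
   $O(\log N+n\sqrt{\log n})$ \\
Any greedy program$^*$ & $O(n\log n)$ &
   $(1+\epsilon)\log N+O(n(\log\log n)^2)$ \\
$n$ set minima in $d$ adaptive batches$^*$ &
   $O(n\min\{d,\log n\})$ \cite{gkks} &
   $(1+\epsilon)n\log d+O(n(\log\log n)^2)$ \\
$d$ successive minimum bases$^*$ & $O(n\log n)$ &
   $(1+\epsilon)n\log d+O(n(\log\log n)^2)$ \\
\hline
\end{tabular}
\end{center}
\end{table}

We study the question of when a problem has a shallow comparison tree.
The question lies beneath the fastest algorithms for path evaluation and
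minimum spanning trees (MSTs).  Buchsbaum et al.~\cite{bgkrtw},
following Dixon, Rauch, and Tarjan~\cite{drt}, verify an MST by running
a precomputed comparison tree on each of many small subproblems.  Their
linear bound rests on Koml\'os's proof~\cite{komlos} that shallow trees
exist.  Pettie and Ramachandran~\cite{pr} showed that the time needed to
construct an MST is proportional to the depth of an optimal comparison
tree.

The standard obstacle to a shallow tree is a count of leaves: if every
tree for a problem has at least $N$ leaves, then every tree has depth at
least $\log N$.  Fredman~\cite{fredman} proved that this bound can be
met to within $2n$ when the task is to sort $n$ keys whose order is one
of $N$ possibilities.  We prove that the count of leaves is nearly the
only obstacle for \emph{every} comparison problem.  Any tree with $N$
leaves, no matter how deep, can be simulated with about $\log N$
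comparisons plus a term that is nearly linear in $n$.  (See
Table~\ref{tab:bounds}.)  The given tree may even branch on the result
of an arbitrary greedy optimization.  To prove an upper bound on
comparisons, one can therefore write down any convenient algorithm and
count its executions.

The usual way to balance a tree is to test whether the input reaches a
node that splits the leaves evenly.  For a comparison tree such a test
is the verification of a partial order, which can take $\Omega(n)$
comparisons and yields one bit.  Fredman's method does not apply either.
It needs each leaf to predict the result of every comparison, and a leaf
in general determines only a partial order.  We get around these
difficulties with three ideas.

The first is to attach to each execution a rough location, or
\emph{address}, for each key.  The addresses are precise enough to imply
all the relations that the execution discovers, apart from those inside
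small sets called \emph{cells}.  They are also cheap to describe.  The
encoding that shows this is due to Miltersen~\cite{miltersen}, who
devised it for the set maxima problem.

The second is to let the possible executions, together with their
addresses, vote on the next comparison.  We show that whenever the
simulation is stuck, there is one key on which all the voters can make
progress.  For each voter, either the address of this key has not been
checked, or the missing comparison lies inside a cell.

The third is a way to sort the cells without knowing them.  The cells
depend on the part of the execution that has not happened yet, and the
voters disagree about them.  The possibilities are nested, however, and
a token scheme serves all of them at once.

Section~\ref{sec:problems} gives definitions and discusses earlier work.
Sections~\ref{sec:addresses} and~\ref{sec:clusters} develop the encoding
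and the token scheme.  Section~\ref{sec:greedy} proves the main result,
Theorem~\ref{thm:main}.  Section~\ref{sec:det} proves the deterministic
bound, Theorem~\ref{thm:det}.  Section~\ref{sec:apps} derives
consequences, and Section~\ref{sec:remarks} lists what remains open.

\section{Problem Definitions and Previous Work}
\label{sec:problems}

Logarithms are binary.  The input consists of $n$ \emph{keys} with
distinct unknown values; ties can be broken by index.  Only the order of
the values matters, so we identify an input with an \emph{order} of the
keys.  At any point in an algorithm, an order is \emph{consistent} if it
agrees with all the comparisons made so far, and a fact is \emph{known}
if it holds in every consistent order.  We charge for comparisons only,
and we never make a comparison whose result is known.  We assume that
$n$ exceeds a suitable constant, since otherwise we can sort.

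\subsection{Greedy Queries}

\begin{description}
\item[Greedy Query:] Given a set $Q$ of keys and a submodular function
$f$ on the subsets of $Q$ with $f(\emptyset)=0$, return the vector $v$
defined by $v_e=f(S_e\cup\{e\})-f(S_e)$ for $e\in Q$, where $S_e$ is the
set of keys in $Q$ smaller than $e$.
\end{description}

If $f$ is the rank function of a matroid, $v$ is the incidence vector of
the minimum-weight basis; MSTs are a special case.  If
$f(A)=\min\{|A|,j\}$, the answer identifies the set of the $j$ smallest
keys of $Q$.  The choices $j=1$ and $j=|Q|-1$ give a \emph{minimum
query} and a \emph{maximum query}, respectively.  A comparison is a
minimum query on two keys.

Write $v(A)=\sum_{e\in A}v_e$.  An \emph{ideal} of a partial order is a
downward-closed set.  We need one standard fact.

\begin{lemma}[\cite{edmonds,bct}]
\label{lemma:greedy}
For each possible answer $v$ to a greedy query $(Q,f)$ there is a
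partial order $P_v$ on $Q$ such that $v(A)\le f(A)$ for all $A\subseteq
Q$, with equality if and only if $A$ is an ideal of $P_v$.  Every order
that gives the answer $v$ extends $P_v$.
\end{lemma}

For a minimum query, $P_v$ puts the winner below all the other keys of
$Q$.  For a maximum query, it puts the winner above them.

\subsection{Balancing}

A \emph{greedy program} is a finite rooted tree in which each internal
node holds a greedy query and has a child for each answer.  Each order
determines a path from the root to a leaf.  We delete the nodes that no
order reaches, and we call the number $N$ of remaining leaves the
\emph{size} of the program.  A \emph{min-max program} uses only minimum
and maximum queries, and a \emph{comparison tree} uses only comparisons.

\begin{description}
\item[Balancing:] Given a greedy program and a probability distribution
$p$ on its leaves, find the leaf $\ell$ that the input reaches, using
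not many more than $\log(1/p(\ell))$ comparisons.
\end{description}

The distribution is a choice of weights, not an assumption about the
input.  The uniform distribution gives the target $\log N$.  If the
input is promised to lie in some set of orders, we can take $p$ to be
uniform on the leaves that these orders reach.

For a leaf $\ell$, let $G_\ell$ be the directed graph on the keys that
has an arc $(a,b)$ whenever $a$ is strictly below $b$ in $P_v$ for some
answer $v$ on the path to $\ell$.  In every order that reaches $\ell$,
each arc of $G_\ell$ leads from a smaller key to a larger one.
Connectivity in directed graphs and partial orders will always ignore
directions.

Fredman~\cite{fredman} obtained the bound $\log N+2n$ when each leaf
determines a total order; Moran and Yehudayoff~\cite{my} gave the
corresponding bound in terms of entropy.  Kahn and Saks~\cite{ks} showed
that $O(\log N)$ comparisons suffice when the possible orders are the
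extensions of a known partial order.  Matching a counting bound for
tasks other than sorting has required a separate argument for each task.
Examples are path maxima in trees~\cite{komlos}, the production of
partial orders~\cite{yao89}, and \emph{set maxima}~\cite{gyy}, which
asks for the maximum of each of $n$ given sets.  Goddard et
al.~\cite{gkks} solved set maxima with $O(n)$ expected comparisons.  A
recent preprint \cite[Thm.~6.5]{cuts} gives comparison trees of linear
depth for MSTs.

The work closest to ours is that of Miltersen~\cite{miltersen}, who
solved set maxima deterministically with $O(n\log\log n)$ comparisons.
He showed that a procedure that recursively splits keys at their median,
possibly discarding some, can be simulated with $O(\log N+n\log\log n)$
comparisons if it has $N$ executions.  He then bounded $N$ for set
maxima by the encoding we use in Section~\ref{sec:addresses}.  His
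simulation, like ours, looks ahead by weighted voting, in the tradition
of Fredman's algorithm and the weighted majority algorithm~\cite{lw}.
In his application the graph of relevant pairs is known in advance.  In
ours it is the unknown graph $G_\ell$, and the program has no prescribed
form.

In other models, communication protocols can be balanced to logarithmic
depth~\cite{kn}, and Agarwal, Ben-David, and Blais~\cite{abb} relate the
size of Boolean decision trees to their information cost.

\section{Addresses and Cells}
\label{sec:addresses}

Fix a directed graph $G$ on the keys and positive integers $L$ and $K$.
A \emph{coding} assigns to each key $e$ an $L$-bit string $c(e)$, which
we also read as an integer, such that $c(a)\le c(b)$ for every arc
$(a,b)$ and no string is assigned to more than $K$ keys.  For a string
$s$, let $G[s]$ be the subgraph induced by the keys whose codes have
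prefix $s$.

The \emph{address} $\alpha(e)$ is the shortest prefix $s$ of $c(e)$ such
that the component of $e$ in $G[s]$ has at most $K$ keys.  This
component is the \emph{cell} of $e$.  The keys in the cell of $e$ lie in
the same component as $e$ for every shorter prefix, so they have the
same address and the same cell as $e$.  Hence the cells partition the
keys.

The next lemma is Miltersen's \cite[Lem.~3]{miltersen}, with the size
threshold made a parameter.  We include the proof for completeness.

\begin{lemma}
\label{lemma:count}
As $c$ ranges over all codings of $G$, the number of different address
maps $\alpha$ is at most
\[
M=(16(L+1))^n\,2^{nL/K}.
\]
\end{lemma}

\begin{proof}
Fix a list of the spanning forests of $G$, and consider a coding $c$.
The \emph{level} of an arc is the length of the longest common prefix of
the codes of its ends.  Let $y(e)=\sum_{i=1}^{L}c_i(e)4^{-i}$, where
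$c_i(e)$ is bit $i$ of $c(e)$, and give arc $(a,b)$ the cost
$y(b)-y(a)$.  An arc of level $L$ costs zero.  Since $c(a)\le c(b)$, an
arc of level $j<L$ costs between $\frac23 4^{-j-1}$ and $\frac43
4^{-j-1}$.  Thus arcs of higher level are strictly cheaper.

Let $F$ be the first forest of minimum cost on the list.  The cost of a
forest depends only on its in-degrees and out-degrees, so $F$ is the
first forest on the list that has its degrees.  Each of the two degree
sequences has sum at most $n$, so it has at most $\binom{2n}{n}\le 4^n$
possible values.  Over all codings, therefore, at most $16^n$ forests
$F$ occur.

Call the components of the graphs $G[s]$ with $|s|=j$ the
\emph{$j$-components}.  They are the components formed by the arcs of
level at least $j$.  Because $F$ is a minimum spanning forest, they are
also the components formed by the arcs of $F$ of level at least $j$.
Hence $F$ and the levels of its arcs, for which there are at most
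$(L+1)^n$ choices, determine all the $j$-components, and with them the
lengths of all the addresses.

Finally, for each $j<L$ and each $j$-component with more than $K$ keys,
write down bit $j+1$ of the code of its key of least index.  This takes
at most $nL/K$ bits.  Bit $j+1$ changes across an arc of level $j$ and
is preserved across an arc of higher level, so we can recover it for
every key in the component.  This recovers every bit of every address.
\end{proof}

\section{Sorting Nested Clusters}
\label{sec:clusters}

Our main algorithm keeps a \emph{ledger} of comparisons it would like to
have made.  The ledger is an undirected multigraph on the keys,
initially with no edges, whose edges are labeled with binary strings.
It supports one operation:

\begin{description}
\item[$\enter(a,b,s)$] Given two keys $a$ and $b$ whose relative order
is not known, add an edge $\{a,b\}$ with label $s$.
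\end{description}

Arbitrary comparisons may be made between operations.  Let $E[s]$
consist of the edges whose labels have prefix $s$.  A \emph{cluster} is
a component, with at least one edge, of $E[s]$ for some $s$.  If two
clusters share an edge, then one contains the other, because their
strings are both prefixes of the label of that edge.  We want to do
enough sorting that no cluster with at most $K$ keys acquires many
edges, where $K\ge2$.

For a cluster $C$, let $\sigma(C)$ be the least number of further
comparisons that suffice, in the worst case, to sort the keys of $C$.
For a fixed set of keys this number never increases.  Let
$k=\lceil\log(3K\log K)\rceil$.

To perform $\enter(a,b,s)$, add the edge and place on it $k+1$ tokens,
one of each type $0,1,\ldots,k$.  Call a cluster $C$ \emph{$i$-ready} if
$\sigma(C)\le 2^i$ and its edges hold at least $2^i$ tokens of type $i$.
Then repeat the following step as long as possible.  Choose an $i$ for
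which there is an $i$-ready cluster, choose an $i$-ready cluster $C$
that is maximal under inclusion, sort its keys with at most $\sigma(C)$
comparisons, and remove all the tokens of type $i$ from its edges.
Keeping a separate account for each scale of cost is reminiscent of
Meyerson's parking permit problem~\cite{meyerson}.

\begin{lemma}
\label{lemma:ledger}
A sequence of $m$ $\enter$ operations makes at most $(k+1)m$
comparisons.  After any such sequence, a cluster with $j\le K$ keys has
at most $9j\log K$ edges.
\end{lemma}

\begin{proof}
Each sort removes at least as many tokens as it makes comparisons, which
gives the first statement.

For the second, let the cluster $C$ be a component of $E[s]$.  At each
earlier time, the edges then in $E[s]$ partition the keys of $C$ into
components, counting isolated keys.  Call these \emph{groups}.  For the
analysis, give each group $B$ a \emph{debt} $\delta(B)$, initially zero,
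and call an edge \emph{fresh} when it is entered.  When an edge joins
two groups with $j_1$ and $j_2$ keys, the debt of the new group is the
sum of their debts plus a charge of $3\log\binom{j_1+j_2}{j_1}$.
Whenever the order of the keys of a group becomes known, \emph{reset}
the group: set its debt to zero, and declare its edges no longer fresh.

Sorted lists of lengths $j_1$ and $j_2$ can be merged with at most
$\lceil\log\binom{j_1+j_2}{j_1}\rceil+\min\{j_1,j_2\}$
comparisons~\cite{hl}.  This is at most the charge, because
$\log\binom{j_1+j_2}{j_1}\ge\min\{j_1,j_2\}\ge1$.  Hence
$\sigma(B)\le\delta(B)$ at all times.  The charges telescope to
$3\log j!\le 3j\log K\le 2^k$, which also bounds every debt.

We claim that if $\delta(B)\le 2^i$ and $i\le k$, then every fresh edge
of $B$ still has its token of type $i$.  Suppose that a fresh edge lost
this token when a cluster $C'$ was sorted, and let $B'$ be the group of
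the edge at that time.  No group containing the edge has been reset, so
at that time $\sigma(B')\le\delta(B')\le 2^i$.  The clusters $B'$ and
$C'$ share an edge and are therefore nested.  If $B'$ properly contained
$C'$, it would have been $i$-ready, contrary to the maximality of $C'$.
Thus $C'$ contained $B'$, and sorting $C'$ reset $B'$.  This contradicts
the freshness of the edge and proves the claim.

At the end of an operation no cluster is $i$-ready for any $i$.  For a
group $B$, take the least $i\ge0$ with $\delta(B)\le2^i$.  By the claim,
$B$ has fewer than $2^i$ fresh edges.  A debt is either zero or at least
three, so $B$ has at most $2\delta(B)$ fresh edges.  When the next edge
is entered, the group that receives it is unsorted, so its debt is at
least one, and it has at most $2\delta(B)+1\le3\delta(B)$ fresh edges.
Thus no group ever has more than $3\delta(B)$ fresh edges.

Every edge of $C$ is either fresh at the end or ceases to be fresh in
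one reset.  The debts cancelled by resets and the final debt sum to
$3\log j!$.  Hence $C$ has at most $9\log j!\le 9j\log K$ edges.
\end{proof}

\section{Balancing Greedy Programs}
\label{sec:greedy}

We simulate the program from the root down.  The simulation maintains a
\emph{current node}, which every consistent order reaches.  Whenever the
answer to the query at this node is known, it moves to the corresponding
child.  Thus it can only arrive at the correct leaf.  The issue is which
comparisons to make when the answer is not known.

\subsection{Pivots and Records}

Let $L=\lfloor\log(n/\log n)\rfloor$ and $K=\lceil\log^3 n\rceil$.
Begin by choosing a uniformly random set of $2^L-1$ keys, the
\emph{pivots}, and sorting them.  This takes $O(n)$ comparisons and is
the only use of randomness.  Let $c(e)$ be the number of pivots no
larger than $e$, written with $L$ bits.  For any $i$, at most one
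comparison decides whether $c(e)\ge i$.  Let $\kappa(e)$ be the longest
string known to be a prefix of $c(e)$.

Call an order \emph{regular} if no $K$ consecutive keys are all
non-pivots.  There are at least $n/(4\log n)$ pivots, so a fixed input
fails to be regular with probability at most
\begin{equation}
\label{eq:irregular}
n\left(1-\frac{1}{4\log n}\right)^{K}=n^{-\Omega(\log n)}.
\end{equation}

If a regular order reaches the leaf $\ell$, then $c$ is a coding of
$G_\ell$ and defines an address map $\alpha$.  We call $(\ell,\alpha)$
the \emph{record} of the order.  By Lemma~\ref{lemma:count}, each leaf
occurs in at most $M$ records, where $\log M=O(n\log\log n)$.  A record
is \emph{live} if it is the record of some consistent regular order.  It
is \emph{confirmed at $e$} if $\alpha(e)$ is a prefix of $\kappa(e)$.
Once confirmed at $e$, it remains so.

\begin{lemma}
\label{lemma:probe}
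Suppose the records have non-negative weights with sum $W$.  For any key
$e$ and integer $t\ge0$, we can make at most $t$ comparisons after which
the records that are live but not confirmed at $e$ have total weight at
most $2^{1-t}W$.
\end{lemma}

\begin{proof}
For each record, the codes with prefix $\alpha(e)$ form an interval
$[i,j)$ of integers.  Place the weight of the record on both $i$ and
$j$, so that $2W$ is placed in all.  Call an integer $i$ \emph{open} if
it is not known whether $c(e)\ge i$.  Testing a weighted median of the
open integers closes it and all those on one side of it, and so at least
halves the weight on open integers.  After $t$ tests, this weight is at
most $2^{1-t}W$.  If neither end of the interval of a record is open,
then it is known whether $c(e)$ lies in the interval, and the record is
either confirmed at $e$ or not live.
\end{proof}

\subsection{Requests}

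A \emph{request} is a triple $(a,b,e)$ of keys with the following two
properties.  (The key $e$ may equal $a$ or $b$.)
\begin{itemize}
\item[(i)] The relative order of $a$ and $b$ is not known.
\item[(ii)] In every consistent order, $a$, $b$, and $e$ lie in one
component of $G_\ell[\kappa(e)]$, where $\ell$ is the leaf that the
order reaches.
\end{itemize}

\begin{lemma}
\label{lemma:request}
If the answer to the query at the current node is not known, then there
is a request.
\end{lemma}

\begin{proof}
Let $(Q,f)$ be the query, and let $V$ be the set of answers given by
consistent orders.  Call a pair $(C,h)$ \emph{faithful} if $C\subseteq
Q$, $h$ is a function on the subsets of $C$, and for every $v\in V$ and
$A\subseteq C$ we have $v(A)\le h(A)$, with equality if and only if $A$
is an ideal of the restriction $P_v|C$.  In particular, $v(C)=h(C)$.
The pair $(Q,f)$ is faithful by Lemma~\ref{lemma:greedy}.  Among the
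faithful pairs such that the vectors in $V$ do not all agree on $C$,
choose one with $|C|$ minimum.  Then $|C|\ge2$.

Call a set $A$ with $\emptyset\ne A\subset C$ and $A\ne C$ a
\emph{split} if it is an ideal of $P_v|C$ for every $v\in V$.  We claim
that there is no split.  Suppose $A$ is one.  A subset of $A$ is an
ideal of $P_v|A$ exactly when it is an ideal of $P_v|C$, so $(A,h)$ is
faithful.  A subset $B$ of $C\setminus A$ is an ideal of
$P_v|(C\setminus A)$ exactly when $A\cup B$ is an ideal of $P_v|C$.
Since $v(A)=h(A)$, the set $C\setminus A$ with the function $B\mapsto
h(A\cup B)-h(A)$ is also faithful.  The vectors in $V$ disagree on $A$
or on $C\setminus A$, which contradicts the choice of $C$.

The claim has three consequences.  First, $P_v|C$ is connected for every
$v\in V$.  Otherwise $C$ has a partition into non-empty ideals $A$ and
$B$ of some $P_v|C$, whence $h(A)+h(B)=h(C)$.  Then every $v'\in V$ has
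$v'(A)+v'(B)=h(A)+h(B)$.  This forces $v'(A)=h(A)$, so $A$ is a split.

Second, $C$ contains keys $a$ and $b$ whose relative order is not known.
Otherwise the smallest key of $C$ by itself would be a split.

Third, let $s$ be the longest common prefix of the strings $\kappa(e)$
for $e\in C$.  Then $\kappa(e)=s$ for some $e\in C$.  Otherwise each of
these strings begins with $s0$ or $s1$, and both cases occur.  The keys
of the first kind are known to be smaller than those of the second, so
they form a split.

In every consistent order, all the keys of $C$ have codes with prefix
$s$, and $G_\ell$ contains the relations of the connected partial order
$P_v|C$.  Hence $(a,b,e)$ is a request.
\end{proof}

\subsection{The Algorithm}

Let $0<\epsilon\le1$, let $k$ be as in Section~\ref{sec:clusters}, and
let $t=2+\lceil(k+3)/\epsilon\rceil$.  Then $k=O(\log\log n)$ and
$t=O((\log\log n)/\epsilon)$.  Each record $z=(\ell,\alpha)$ has a
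counter $r(z)$, initially zero.  Let $u(z)$ be the number of keys at
which $z$ is confirmed.  The \emph{weight} of $z$ is
\[
w(z)=p(\ell)\,2^{-t(u(z)+r(z))}
\]
if $z$ is live, and zero otherwise.  Let $W$ be the total weight.
Initially $W\le M$.

After sorting the pivots, run the simulation.  Whenever the answer at
the current node is not known, proceed as follows.  If $W=0$, sort all
the keys.  Otherwise perform a \emph{round}:

\begin{description}
\item[Step 1:] Find a request $(a,b,e)$.  Add one to $r(z)$ for every
record $z$ that is confirmed at $e$.
\item[Step 2:] Perform $\enter(a,b,\kappa(e))$.
\item[Step 3:] Apply Lemma~\ref{lemma:probe} to $e$ and $t$, using the
weights as they were at the start of the round.
\end{description}

A round need not compare $a$ with $b$, and the same request may recur.
We measure progress by the weights alone.

\begin{lemma}
\label{lemma:drop}
Each round multiplies $W$ by at most $2^{2-t}$.
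\end{lemma}

\begin{proof}
No weight increases.  If a record is confirmed at $e$ at the end of the
round, then either $r(z)$ or $u(z)$ has grown, so its weight has been
multiplied by at most $2^{-t}$.  By Lemma~\ref{lemma:probe}, the other
live records have total weight at most $2^{1-t}W$.  The new total is at
most $3\cdot2^{-t}W$.
\end{proof}

\begin{lemma}
\label{lemma:budget}
If the input is regular and $z$ is its record, then $r(z)\le 9n\log K$
after every round.
\end{lemma}

\begin{proof}
Let $z=(\ell,\alpha)$, and let $C$ be a cell with address $s$.  By (ii),
the ends of a ledger edge with label $s'$ lie in one component of
$G_\ell[s']$.  Hence any edge of $E[s]$ with one end in $C$ has both
ends in $C$.  These edges form clusters on disjoint subsets of $C$, each
with at most $K$ keys.  By Lemma~\ref{lemma:ledger}, there are at most
$9|C|\log K$ of them.

Suppose a round with request $(a,b,e)$ increases $r(z)$.  Then
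$\alpha(e)$ is a prefix of $\kappa(e)$.  The edge entered in this round
thus belongs to $E[\alpha(e)]$, and by (ii) its ends are in the cell of
$e$.  Summing over the cells gives the lemma.
\end{proof}

\begin{theorem}
\label{thm:main}
For every greedy program on $n$ keys, every distribution $p$ on its
leaves, and every $\epsilon\in(0,1]$, there is a randomized algorithm
that always finds the leaf $\ell$ reached by the input.  On every input
it makes at most
\[
(1+\epsilon)\log\frac{1}{p(\ell)}
 +O\!\left(\frac{n(\log\log n)^2}{\epsilon}\right)
\]
comparisons, both in expectation and with probability $1-n^{-\Omega(\log
n)}$.  The constants are absolute.
\end{theorem}

\begin{proof}
Suppose that the input is regular and $p(\ell)>0$.  Its record is always
live, and by Lemma~\ref{lemma:budget} its weight is always at least
$p(\ell)2^{-t(n+9n\log K)}$.  By Lemma~\ref{lemma:drop}, the number $R$
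of rounds satisfies
\[
(t-2)R\le\log\frac1{p(\ell)}+\log M+t(n+9n\log K).
\]
By Lemma~\ref{lemma:ledger}, the rounds make at most $(t+k+1)R$
comparisons, and the choice of $t$ gives $t+k+1\le(1+\epsilon)(t-2)$.
Adding the cost of sorting the pivots gives the stated bound.

The algorithm also halts on every other input.  Indeed, as long as
$W>0$, the run so far is also the run on some regular input whose leaf
has positive probability, and we have bounded the number of rounds for
each of the finitely many such inputs.  No run makes more than
$\binom n2$ comparisons.  By (\ref{eq:irregular}), the event that the
input is not regular therefore adds $O(1)$ to the expectation.
\end{proof}

In particular, if $\log N=\omega(n(\log\log n)^2)$, then $(1+o(1))\log
N$ comparisons suffice.  Any zero-error algorithm that identifies the
leaf needs at least $\log N$ expected comparisons on some input.

\section{Deterministic Balancing}
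\label{sec:det}

Without randomness we cannot choose evenly spread pivots in advance.  We
instead let the set of pivots grow during the simulation, and we let the
voters guess the ranks of the pivots.  The voters then disagree about
the codes, so the ledger is not available, and we use smaller cells in
which we can afford to compare every pair.  In this section the program
is a min-max program.

\subsection{Candidates}

Let $L=\lceil\log n\rceil$ and $K=\lceil\sqrt{\log n}\,\rceil$.  Let
$c(e)\in\{0,\ldots,n-1\}$ be the rank of $e$, written with $L$ bits.  If
an order reaches $\ell$, then $c$ is a coding of $G_\ell$, so every
order has a record $(\ell,\alpha)$.  The bound of
Lemma~\ref{lemma:count} is now $\log M=O(n\sqrt{\log n})$.  For a given
record, let $\lo(e)$ and $\hi(e)$ be the least and greatest ranks with
prefix $\alpha(e)$.

Maintain a sorted list $\Lambda$ of keys, initially empty.  A
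\emph{candidate} is a triple $z=(\ell,\alpha,\rho)$ such that some
consistent order has record $(\ell,\alpha)$ and gives each $e\in\Lambda$
the rank $\rho(e)$.  A triple that ceases to have this property is
\emph{eliminated}.  When a key is inserted into $\Lambda$, each
candidate is replaced by its \emph{extensions}, the candidates obtained
by assigning a rank to the new key.

Let $\pred(e)$ be the largest key in $\Lambda$ known to be no larger
than $e$, and let $\suc(e)$ be the smallest key in $\Lambda$ known to be
no smaller than $e$.  If there is none, use a sentinel of rank $-1$ or
$n$, respectively.  A candidate makes two \emph{claims} about each key
$e$.  The lower claim is \emph{verified} if $\rho(\pred(e))\ge\lo(e)$,
and the upper claim is verified if $\rho(\suc(e))\le\hi(e)$.  A verified
claim stays verified, also in extensions.  Both claims about a key in
$\Lambda$ are verified.

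Let $u(z)\le 2n$ be the number of verified claims of $z$.  Let $r(z)$ be
a counter that is initially zero and is inherited by extensions.  The
ranks that $\rho$ uses divide the remaining ranks into $|\Lambda|+1$
runs, possibly empty, of lengths $m_0,\ldots,m_{|\Lambda|}$.  The weight
of $z$ is
\[
w(z)=p(\ell)\,2^{-u(z)-r(z)}\prod_i\Cat(m_i),
\]
where $\Cat(m)$ is the $m$th Catalan number.  A key inserted into a
given position of $\Lambda$ must take a rank in the corresponding run.
Since $\Cat(m)=\sum_{j=0}^{m-1}\Cat(j)\Cat(m-1-j)$ for $m\ge1$, the
Catalan products of the extensions of $z$ sum to at most that of $z$.
Thus insertions never increase the total weight $W$.  Initially $W\le
M\cdot\Cat(n)\le 4^nM$.

\begin{lemma}
\label{lemma:detprobe}
Fix a key $e$ and one of the two claims about it.  If this claim is
unverified for candidates of total weight at least $\beta W>0$, then with
at most two comparisons we can reduce the total weight to at most
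$(1-\beta/4)W$.
\end{lemma}

\begin{proof}
The key $e$ is not in $\Lambda$.  By symmetry, suppose the claim is the
lower one.  For each candidate $z$ for which it is unverified, let $i(z)$
be the number of keys in $\Lambda$ to which $z$ gives a rank less than
$\lo(e)$.  Let $i$ be a weighted median of these numbers.  Let $j$ be
the number of keys in $\Lambda$ that are actually smaller than $e$.  At
most two comparisons decide whether $j>i$, $j<i$, or $j=i$.

If $j>i$, the claim becomes verified for the candidates with $i(z)\le
i$.  If $j<i$, the candidates with $i(z)\ge i$ are eliminated.  If
$j=i$, insert $e$ into $\Lambda$; this verifies the claim in every
extension.  In each case, candidates of total weight at least $\beta
W/2$ lose at least half their weight.
\end{proof}

\subsection{The Algorithm}

Maintain a current node as in Section~\ref{sec:greedy}, and sort all the
keys if $W$ ever becomes zero.  Suppose the winner of the query at the
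current node is not known.  Let $X$ be the set of keys that win it in
some consistent order.  Then $|X|\ge2$, and no two keys of $X$ have a
known relative order.  Choose $a\in X$ with $\pred(a)$ smallest and
$b\in X$ with $\suc(b)$ largest; possibly $a=b$.  These choices do not
depend on a candidate.

If one of the claims about $a$ and $b$ is unverified for at least a
fifth of the weight, apply Lemma~\ref{lemma:detprobe} to it.  Otherwise
perform a \emph{direct step}: add one to $r(z)$ for each candidate $z$
all of whose claims about $a$ and $b$ are verified, and then compare any
two keys of $X$.  Repeat until the current node is a leaf.

\begin{lemma}
\label{lemma:direct}
If a direct step increases the counter of the candidate of the actual
input, then $X$ lies in one cell of that input.
\end{lemma}

\begin{proof}
The rank of any key $e$ lies in its \emph{window}
$[\rho(\pred(e)),\rho(\suc(e))]$.  If $a\ne b$, then $\pred(b)$ is
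smaller than $\suc(a)$, since otherwise $a$ would be known to be smaller
than $b$.  Hence the windows of $a$ and $b$ intersect, and by the choice
of $a$ and $b$ their union contains the window of every key in $X$.

Since the claims are verified, every rank in the window of $a$ has
prefix $\alpha(a)$, and every rank in the window of $b$ has prefix
$\alpha(b)$.  The windows intersect, so one of these addresses is a
prefix of the other.  Let $e\in\{a,b\}$ have the shorter address.  Then
the code of every key in $X$ has prefix $\alpha(e)$.  The actual winner
is in $X$ and is adjacent in $G_\ell$ to every other key of $X$.  Thus
$X$ lies in the component of $e$ in $G_\ell[\alpha(e)]$.
\end{proof}

\begin{theorem}
\label{thm:det}
For every min-max program on $n$ keys and every distribution $p$ on its
leaves, there is a deterministic algorithm that finds the leaf $\ell$
reached by the input with $O(\log(1/p(\ell))+n\sqrt{\log n})$
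comparisons.
\end{theorem}

\begin{proof}
An application of Lemma~\ref{lemma:detprobe} multiplies $W$ by at most
$19/20$.  There are at most four claims about $a$ and $b$, so a direct
step halves at least a fifth of the weight, and multiplies $W$ by at
most $9/10$.  Either kind of step makes at most two comparisons.

Direct steps compare distinct pairs, and at most $nK/2$ pairs lie within
cells.  By Lemma~\ref{lemma:direct}, the candidate of the actual input
always has $r(z)\le nK/2$.  Its weight is therefore at least
$p(\ell)2^{-2n-nK/2}$.  Since initially $W\le4^nM$, the number of steps
is $O(\log(1/p(\ell))+\log M+nK)$.
\end{proof}

\subsection{Remarks}

The deterministic algorithm compares only keys that occur in queries on
the path to the current node.  It therefore applies also when the keys
become available one at a time, provided that each is available when the
program first asks about it.

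Both algorithms need to know the whole program, since they look ahead to
queries that have not been reached.  Neither answers queries chosen by
an outside adversary.

\section{Applications}
\label{sec:apps}

\subsection{Size, Depth, and Entropy}

A \emph{comparison problem} specifies a non-empty set of acceptable
outputs for each order of the keys.  A program solves it if each leaf
has an output that is acceptable for all the orders reaching that leaf.
Let $D$ be the least depth of a comparison tree that solves the problem.
Let $S$ be the least size of a min-max program that solves it.  A
comparison tree of depth $D$ has at most $2^D$ leaves, so
Theorem~\ref{thm:det} gives the following.

\begin{corollary}
\label{cor:size}
For every comparison problem, $\log S\le D=O(\log S+n\sqrt{\log n})$.
The same holds if $S$ is the least size of a comparison tree that solves
the problem.
\end{corollary}

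In particular, a problem can be solved with $o(n\log n)$ comparisons if
and only if it has comparison trees of size $n^{o(n)}$.

For randomized algorithms there is a sharper statement.  Let $D_0$ be the
least worst-case expected number of comparisons of a zero-error
algorithm for the problem.  For a distribution $\mu$ on the orders, let
$I(\mu)$ be the least entropy of the leaf reached by a random input,
over all greedy programs that solve the problem.  Let $I=\max_\mu
I(\mu)$.

\begin{corollary}
\label{cor:entropy}
For every comparison problem and every $\epsilon\in(0,1]$,
\[
I\le D_0\le(1+\epsilon)I+O(n(\log\log n)^2/\epsilon).
\]
\end{corollary}

\begin{proof}
By the minimax principle~\cite{yao77}, $D_0$ is the maximum over $\mu$
of the least expected depth of a comparison tree that solves the
problem.  The expected depth of a binary tree is at least the entropy of
its leaf, which gives the lower bound.  For the upper bound, fix $\mu$
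and a program that attains $I(\mu)$.  Apply Theorem~\ref{thm:main} with
$p$ equal to the distribution of the leaf, average over $\mu$, and fix
the best choice of pivots.
\end{proof}

\subsection{Adaptive Minima and Maxima}

Suppose that at most $m$ minimum and maximum queries arrive in $d$
batches, and that the sets in each batch are a given function of the
answers to the earlier batches.  Set maxima and the path maxima needed
for MST verification are cases with $d=1$.  Another case is the
evaluation of a network of depth $d$ with $m$ minimum and maximum gates
of unbounded fan-in.  For $m=n$, treating the batches separately by the
algorithm of Goddard et al.~\cite{gkks} takes $O(nd)$ expected
comparisons.

We count executions by extending the usual count for set maxima, which
is due to Fredman (see~\cite{gyy}).  For each key and each batch, record
how many minimum queries and how many maximum queries the key wins.
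These $2dn$ numbers determine all the answers, one batch at a time.
Indeed, among all ways to select one key from each minimum query of a
batch, the correct one is the only one that minimizes the sum of the
selected values, so no other selection uses each key equally often.  The
same argument applies to maxima.  Hence $N\le\binom{2dn+m}{m}$.  For
$m=n$ this gives $\log N\le n\log d+O(n)$, and we obtain:

\begin{corollary}
\label{cor:batches}
Any $n$ minimum and maximum queries in $d$ batches can be answered with
$(1+\epsilon)n\log d+O(n(\log\log n)^2/\epsilon)$ expected comparisons,
or with $O(n\log d+n\sqrt{\log n})$ comparisons deterministically.
\end{corollary}

The term $n\log d$ is necessary.  If $d$ divides $n$, such queries can
sort each of $n/d$ groups of $d$ keys, which requires $(n/d)\log
d!=n\log d-O(n)$ comparisons.

\subsection{Successive Minimum Bases}

Let the keys be the elements of a known matroid.  Let $B_1$ be its
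minimum-weight basis, let $B_2$ be the minimum-weight basis of what
remains after $B_1$ is deleted, and so on.  In a graph these are the
successive minimum spanning forests.  A program of $d$ greedy queries
computes $(B_1,\ldots,B_d)$.  Its leaves correspond one-to-one to the
possible values of this sequence, of which there are at most $(d+1)^n$.

\begin{corollary}
\label{cor:bases}
If $(B_1,\ldots,B_d)$ has $N$ possible values, then it can be found with
$(1+\epsilon)\log N+O(n(\log\log n)^2/\epsilon)$ expected comparisons,
and $\log N$ are necessary.
\end{corollary}

The additive term is paid once, not once per basis.

\section{Concluding Remarks}
\label{sec:remarks}

We have shown that the number of executions of a comparison-based
algorithm controls the number of comparisons needed to run it, for
arbitrary algorithms and even when they use greedy optimization as a
primitive.

The results fall short of Fredman's theorem in the additive term.  Some
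such term is needed, since one minimum query has $n$ answers and takes
$n-1$ comparisons.  We do not know whether $O(\log N+n)$ comparisons
always suffice.  Because of this gap, our theorems do not improve the
bounds known for MSTs, MST verification, or a single batch of set
maxima.  We also do not know whether the additive term of
Theorem~\ref{thm:main} can be achieved deterministically.

Finally, our algorithms choose their comparisons by exhaustive search.
They prove that shallow trees exist, but they give no useful bound on
running time.  Such trees yield fast algorithms when a problem can be
reduced to many very small instances \cite{drt,bgkrtw,pr}.  For a
problem with such a reduction, the trees can now be obtained by counting
the executions of any algorithm that solves the small instances.

\end{document}
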